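\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\spe}{sp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
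\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\title{Picard groups of higher real $K$-theory spectra at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_n$ be Lubin--Tate theory of height $n$ at a prime $p$, and let $G$ be a finite subgroup of the extended Morava stabilizer group. Using Rezk's logarithm, we show that $\Pic(E_n^{hG})$ and $\pi_{-1}E_n^{hG}$ have isomorphic subgroups of finite index, for every $p$, $n$ and $G$. For odd $p$ we then determine all pairs $(n,G)$ for which the Picard group is cyclic, and show that it is uncountable for all other pairs. In particular, for a maximal finite subgroup of the stabilizer group that has $p$-torsion, the Picard group is cyclic exactly when $n<p(p-1)$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Picard groups of homotopy fixed points}
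The Picard group $\Pic(R)$ of an $\bE_\infty$-ring $R$ is the group of invertible $R$-modules. It contains the suspension $\Sigma R$, and the first question about it is whether this class generates it.

Let $E=E_n$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\F=\F_{p^n}$. The group $\G_n=\S_n\rtimes\mathrm{Gal}(\F/\F_p)$ acts on $E$. Heard, Mathew and Stojanoska \cite[Thm.~1.5]{HMS} proved that the suspension generates $\Pic(E^{hG})$ when $p$ is odd, $n=p-1$, and $G\subset\G_n$ is finite. They view this as an instance of Hopkins's observation that such Picard groups tend to be cyclic. In this paper we remove the restriction on the height, and find exactly how far the observation holds at odd primes.

\subsection{Comparison with the $(-1)$-stem}
The descent spectral sequence for $\Pic(E^{hG})$ resembles the $(-1)$-stem of the homotopy fixed point spectral sequence (HFPSS) for $E^{hG}$. The differentials agree only in a range, beyond which nonlinear terms appear \cite{MS,HMS}. Our first result says that these terms have only a finite effect on the answer.

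\begin{theorem}\label{thm:A}
For every prime $p$, every height $n$ and every finite subgroup $G\subset\G_n$, the groups $\Pic(E^{hG})$ and $\pi_{-1}E^{hG}$ have isomorphic subgroups of finite index.
\end{theorem}

The reason is that deformations of the unit module over a $K(n)$-local $\bE_\infty$-ring are unobstructed. Inverting Rezk's logarithm turns each class in $\pi_{-1}$ into a formal family of invertible modules, which we then specialize.

\subsection{Higher real $K$-theories at odd primes}
Let $p$ be odd. For a finite subgroup $G\subset \G_n$ put $G_\S=G\cap\S_n$. Let $d$ be the order of $G\cap\mu_{p-1}$, where $\mu_{p-1}\subset\Z_p^\times$ is the torsion of the center. If $p$ divides $|G_\S|$, then $n=m(p-1)$ for an integer $m$. Define
\[
m_0(d)=\begin{cases}3 & d=1,\\ d+1 & d\text{ even},\\ 2d & d\ge 3\text{ odd}.\end{cases}
\]
Since $d$ divides $p-1$, we have $3\le m_0(d)\le p$.

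\begin{theorem}\label{thm:B}
Let $p$ be odd, let $n$ be any height, and let $G\subset\G_n$ be any finite subgroup. The following are equivalent.
\begin{enumerate}
\item $\Pic(E^{hG})$ is generated by $\Sigma E^{hG}$.
\item $\Pic(E^{hG})$ is countable.
\item $\pi_{-1}E^{hG}=0$.
\item Either $p\nmid|G_\S|$, or else $n=m(p-1)$ with $m<m_0(d)$.
\end{enumerate}
When these hold, the Picard group has order $2|G_\S|$ if $p\nmid |G_\S|$, and order $2p^m|G_\S|$ otherwise. When they fail, it has the cardinality of the continuum. If in addition $p^2\nmid|G_\S|$, it then has a subgroup of finite index isomorphic to $\prod_{\mathbb N}\Z/p$.
\end{theorem}

The theorem of \cite{HMS} is the case $n=p-1$. A maximal finite subgroup contains $\mu_{p-1}$, so we obtain the following.

\begin{cor}
Let $p$ be odd, and let $G$ be a maximal finite subgroup of $\S_n$ or of $\G_n$ with $p\mid|G_\S|$. Then $\Pic(E^{hG})$ is cyclic if $n<p(p-1)$, and uncountable if $n\ge p(p-1)$.
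\end{cor}

\begin{rem}
In the uncountable cases we identify the Picard group only up to finite index. At $p=2$, Theorem~\ref{thm:A} reduces the finiteness of the Picard group to that of $\pi_{-1}E^{hG}$, which we do not compute.
\end{rem}

\subsection{Connections with earlier work}
At $p=2$, Heard--Li--Shi \cite{HLS} showed that $\Pic(E^{hC_2})\cong\Z/2^{n+2}$ at every height. Beaudry--Bobkova--Hill--Stojanoska \cite{BBHS} found the noncyclic group $\Z/32\oplus\Z/2$ for $C_4$ at height $2$. Our upper bound in the cyclic range uses the method of \cite{HMS}, which is also the method of \cite{HLS}.

Theorem~\ref{thm:B} requires the Tate spectral sequence of $C_p$ at height $m(p-1)$. For $m=1$ this is due to Hopkins and Miller. For general $m$, the form of the action on $E_*$ and the pattern of differentials were predicted by Hill, Hopkins and Ravenel; see \cite{HHR} and the accounts of their program in \cite{HSW,BR}. We know of no published proof, so we give one. The statement itself (Theorem~\ref{thm:tate}) should be credited to them.

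\subsection{Organization}
Section~\ref{sec:add} states the additive calculation and extracts its $(-1)$-stem. Section~\ref{sec:red}, which is independent of the rest, proves Theorem~\ref{thm:A}. Section~\ref{sec:cyc} proves Theorem~\ref{thm:B}. The second part supplies the additive calculation: the $E_2$-page in Section~\ref{sec:alg}, and the differentials in Section~\ref{sec:top}. The symbol $\doteq$ means equality up to a factor in $\F_p^\times$.

\part{Generalities and computations}

\section{Finite subgroups and the additive spectral sequence}\label{sec:add}

\subsection{Finite subgroups}
Let $p$ be odd. The strict automorphisms in $G_\S$ form a normal cyclic Sylow $p$-subgroup, and the quotient embeds in $\F^\times$ \cite{Hew}. Suppose that this Sylow subgroup is nontrivial. Its subgroup $C=\langle\gamma\rangle$ of order $p$ is then normal in $G$, and $n=m(p-1)$. If $p^2$ divides $|G_\S|$, then $p$ divides $m$.

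Write $\tr y=\sum_j\gamma^jy$ and $\Nm y=\prod_j\gamma^jy$ for $y\in E_*$. A $p$-typical orientation of $E$ and its translate under $\gamma$ define a map $BP_*BP\to E_*$, and hence elements $t_k\in E_{2(p^k-1)}$. Let $\fp_0\subset E_*$ be the ideal generated by $(\gamma-1)E_*$, and put $\fp_k=\fp_0+(t_1,\dots,t_k)$. Call a sequence $y_1,\dots,y_m\in E_{-2}$ \emph{admissible} if each $y_k$ is a unit multiple of $t_k$ modulo $\fp_{k-1}$.

\subsection{The Tate spectral sequence}
A class in $\hH^s(C,E_{2w})$ has \emph{weight} $w$ and \emph{stem} $2w-s$. The differential $d_{2r+1}$ raises the weight by $r$, and we say that it has \emph{length} $r$. Fix a unit $u\in E_{-2}$ and a generator $\beta\in H^2(C,\Z)$. Put
\[
D=\Nm(u)^{-1}\beta^{p-1},\qquad z=\beta^{-1}D^{-1}.
\]
Thus $D$ has stem $2$ and weight $p$, while $z$ has stem $0$ and weight $-p$. An element $y\in E_{-2}$ of trace zero defines a class $[y]\in\hH^{-1}(C,E_{-2})$, of stem $-1$ and weight $-1$.

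\begin{theorem}\label{thm:tate}
For a suitable orientation there is an admissible sequence $y_1,\dots,y_m$ of elements of trace zero with the following properties. Put $e_k=[y_k]$ and $\delta_k=\Nm(y_k/u)$.
\begin{enumerate}
\item The ring $\mathcal O=(E_*/\fp_0)_0$ is $\F\ps{y_1/u,\dots,y_{m-1}/u}$. The norm maps it isomorphically onto $A=\F\ps{\delta_1,\dots,\delta_{m-1}}$, the element $\delta_m$ is a unit of $A$, and
\[\hH^*(C,E_*)=A[D^{\pm1},z^{\pm1}]\otimes\Lambda(e_1,\dots,e_m).\]
\item The elements of $A$, the class $D$, and the $e_k$ are permanent cycles. The differentials are generated by
\[
d_{2p^k-1}(z^{p^{k-1}})\doteq e_k,\qquad
d_{2(p-1)(p^k-1)+1}(z^{(p-1)p^{k-1}}e_k)\doteq\delta_kD^{-1}\qquad(1\le k\le m).
\]
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:alg} and~\ref{sec:top}. Put $A_k=A/(\delta_1,\dots,\delta_{k-1})$ and $e_T=\prod_{i\in T}e_i$. Before the $k$th pair of differentials the page is
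\begin{equation}\label{eq:page}
A_k[D^{\pm1},z^{\pm p^{k-1}}]\otimes\Lambda(e_k,\dots,e_m),
\end{equation}
and after the $m$th pair it is zero. The sources of the $k$th pair are the modules $A_k\cdot D^sz^{p^{k-1}l}e_T$ of the following two types:
\begin{itemize}
\item[$(a_k)$] $p\nmid l$ and $T\subset\{k+1,\dots,m\}$, with length $p^k-1$;
\item[$(b_k)$] $l\equiv-1\bmod p$ and $k\in T\subset\{k,\dots,m\}$, with length $(p-1)(p^k-1)$.
\end{itemize}

\subsection{The $(-1)$-stem}
The differentials of the HFPSS are the Tate differentials that start in nonnegative filtration. Hence the associated graded of $\pi_{-1}E^{hC}$ is made up of the images of the \emph{crossing} differentials. These are the differentials from stem $0$ and negative weight to stem $-1$ and nonnegative weight. For the group $C\times\mu_d$, one keeps only the weights divisible by $d$.

\begin{prop}\label{prop:cross}
Let $d$ divide $p-1$.
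\begin{enumerate}
\item If $m<m_0(d)$, then $\pi_{-1}E^{h(C\times\mu_d)}=0$.
\item If $m\ge m_0(d)$, then some crossing differential of type $(a_1)$ or $(b_1)$ lands in a weight divisible by $d$. Its image is a nonzero torsion-free $A$-module.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Here $m<p$. A target in stem $-1$ is an $A$-multiple of $D^\sigma z^ie_T$ with $|T|=2\sigma+1$, and has weight $w=(p-2)\sigma-1-pi$. A crossing differential requires
\begin{align*}
(a_k):&\quad w\equiv(p-2)\sigma-1\bmod p^k,& 0&\le w<p^k-1,& m&\ge2\sigma+k;\\
(b_k):&\quad w\equiv(p-2)\sigma-1\bmod p^{k+1},& 0&\le w<(p-1)(p^k-1),& m&\ge2\sigma+k+1.
\end{align*}
These conditions exclude $\sigma=0$. Suppose that $d\mid w$.

In type $(a_1)$ we get $w=p-1-2\sigma$. So $d\mid2\sigma$, and $m\ge\mathrm{lcm}(2,d)+1$. In all other types the modulus is at least $p^2$, while $0\le(p-2)\sigma-1<p^2$. So $w=(p-2)\sigma-1$, which gives $d\mid\sigma+1$ and $m\ge2\sigma+2\ge\max(4,2d)$. Both conclusions contradict $m<m_0(d)$.

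(2) If $d=1$ or $d$ is even, put $2\sigma=\mathrm{lcm}(2,d)$ and use
\[
D^\sigma z^\sigma e_2\cdots e_{2\sigma+1}\longmapsto D^\sigma z^{\sigma-1}e_1\cdots e_{2\sigma+1}.
\]
This goes from weight $-2\sigma$ to weight $p-1-2\sigma\ge0$. If $d\ge3$ is odd, use
\[
D^dz^{p-1}e_1\cdots e_{2d}\longmapsto\delta_1D^{d-1}e_2\cdots e_{2d}.
\]
This goes from weight $(p-2)d-p(p-1)<0$ to weight $(p-2)d-(p-1)\ge0$. In both cases the target weight is divisible by $d$, and the page is free over $A$.
\end{proof}

\section{Reduction to the $(-1)$-stem}\label{sec:red}

In this section $p$, $n$ and $G$ are arbitrary. Put $R=E^{hG}$ and $M=\pi_{-1}R$. The map $R\to E$ is a faithful $G$-Galois extension \cite[Prop.~3.6]{HMS}. So $E$ is a perfect $R$-module, and $R$-modules are equivalent to $G$-equivariant $E$-modules. The HFPSS of any such module has a horizontal vanishing line at a finite page, and neither the line nor the page depends on the module \cite[Secs.~3--4]{Mat}. In particular, $M$ is killed by a power of $p$.

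\subsection{Formal families}
For a nonunital $\bE_1$-algebra $Q$, let $1+Q$ denote the fiber of $GL_1(S^0\oplus Q)\to GL_1(S^0)$. For a nonunital $R$-algebra $Q$ such that $E\otimes_RQ$ is even, put
\[
\cP(Q)=\pi_0\bigl(B(1+E\otimes_RQ)\bigr)^{hG}.
\]
If $Q$ is a trivial (square-zero) algebra, then $\cP(Q)=\pi_{-1}Q$, naturally in $Q$.

Let $R[x]=R[x_1,\dots,x_n]$ be the monoid algebra $R\otimes\Sigma^\infty_+\mathbb N^n$, and let $R\ps x$ be its completion. Write $\fx^N=\prod_{|\alpha|\ge N}Rx^\alpha$. The quotient $\fx^N/\fx^{2N}$ is a trivial nonunital $\bE_\infty$-algebra over $R\ps x$, because it comes from a pointed set with zero multiplication.

\begin{prop}\label{prop:exp}
There are compatible group isomorphisms $\exp\colon\pi_{-1}\fx^N\to\cP(\fx^N)$ for $N\ge1$, which commute with the maps of both sides to $\pi_{-1}(\fx^N/\fx^{2N})$.
\end{prop}

\begin{proof}
For a $K(n)$-local $\bE_\infty$-ring $B$, Rezk \cite{Rez} constructs a natural map of spectra $\ell\colon\mathfrak{gl}_1B\to B$. It is obtained by applying the Bousfield--Kuhn functor to the identification $1+b\leftrightarrow b$ of base point components. On relative units, $\ell$ gives $G$-equivariant maps of connective spectra
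\begin{equation}\label{eq:log}
1+E\otimes_R\fx^N\longrightarrow\tau_{\ge0}(E\otimes_R\fx^N),
\end{equation}
and similarly for all quotients $\fx^N/\fx^{N'}$.

For a trivial algebra, the identification $1+b\leftrightarrow b$ is already an infinite loop map, so $\ell$ is this identification. Thus \eqref{eq:log} is an equivalence on each layer $\fx^{2^iN}/\fx^{2^{i+1}N}$. Both sides are complete, so \eqref{eq:log} is an equivalence. Now suspend, take $\pi_0$ of homotopy fixed points, and invert.
\end{proof}

\subsection{Specialization}

\begin{lemma}
There is a map $R\ps x\to R$ of $\bE_2$-$R$-algebras such that the images $f_i$ of the $x_i$ form a system of parameters of $E_0$.
\end{lemma}

\begin{proof}
Choose a system of parameters $a_1,\dots,a_n$ of $E_0$ that lies in $E_0^G$. Let $\mathcal X$ be the space of $\bE_2$-maps $\Sigma^\infty_+\mathbb N\to E$. Since $E$ is even, $\mathcal X$ has a point that sends the generator to $a_i$ \cite[Sec.~3]{ABM}. Pointwise multiplication makes $\mathcal X$ an $\bE_\infty$-monoid with $G$-action, so there is a norm map $\mathcal X\to\mathcal X^{hG}$. It gives an $\bE_2$-map $\Sigma^\infty_+\mathbb N\to R$ that sends the generator to a lift $f_i$ of $a_i^{|G|}$.

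Multiplying these maps gives an $\bE_2$-map $R[x]\to R$. Base change along it induces a monoidal functor from $(x)$-complete modules to $(f)$-complete modules. As $R$ is $(f)$-complete, the induced map on endomorphisms of the unit is the required map.
\end{proof}

Base change along this map is monoidal, and so it induces a homomorphism of Picard groups. Put
\[
I=(f_1,\dots,f_n),\qquad J^N=\fx^N\otimes_{R\ps x}R,\qquad R_N=R/J^N.
\]
Then $R_N$ is an $\bE_1$-$R$-algebra, and $J^N/J^{2N}$ is a trivial nonunital algebra. The $f_i$ form a regular sequence in $E_0$, so $\pi_*(E\otimes_RJ^N)=I^NE_*$. It follows that the homotopy groups of $R_N$ are finite. We write $\spe$ for the maps $\pi_{-1}\fx^N\to\pi_{-1}J^N$, including $\spe\colon M\ps x\to M$ for $N=0$.

\begin{lemma}\label{lem:AR}
The $\Z_p\ps x$-module $M$ is finitely generated. There is an integer $c\geq 1$ such that the following hold for all $N\ge c$.
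\begin{enumerate}
\item For $j=-1,-2$, the kernel of $\pi_jJ^N\to\pi_jR$ maps to zero in $\pi_jJ^{N-c}$.
\item The image of $\pi_{-1}J^N$ in $M$ lies in $I^{N-c}M$.
\item There is a continuous additive section $\sigma\colon M\to M\ps x$ of $\spe$, independent of $N$, with $\sigma(I^NM)\subset\pi_{-1}\fx^{N-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $x_i$ defines maps $X_i\colon J^N\to J^{N+1}$. The module $\bigoplus_NI^NE_t$ is finitely generated over $\Z_p\ps x[X_1,\dots,X_n]$. By the vanishing line, so is $\bigoplus_N\pi_jJ^N$. Choose $c$ so that, for $j=-1,-2$, this module and its submodule of kernels are generated in degrees at most $c$. This gives (1) and (2), as well as the finite generation of $M$.

For (3), let $p^eM=0$. By the Artin--Rees lemma there is a $b$ such that $I^kM\cap M'\subset I^{k-b}M'$ whenever $M'$ is one of the submodules $p^iM$ or $M[p^i]$. Choose a topological $\F_p$-basis $(s_j)$ of $M[p]$ adapted to the two filtrations $M[p]\cap p^iM$ and $M[p]\cap I^kM$. Let $i_j$ and $k_j$ be the two filtration degrees of $s_j$. Write $s_j=p^{i_j}m_j$ with $m_j\in I^{k_j-b}M$. Induction on the order of an element shows that $M$ is the product of the cyclic groups $\langle m_j\rangle$.

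We have $m_j\in I^{k_j-2b}M[p^{i_j+1}]$. So $m_j$ is the specialization of an element $\sigma(m_j)\in(x)^{k_j-2b}M\ps x$ that is killed by $p^{i_j+1}$. This defines $\sigma$.

Now let $v=\sum a_jm_j\in I^NM$ have order $p^l$. Expanding $p^{l-1}v$ in the basis $(s_j)$ shows that the terms of order $p^l$ have $k_j\ge N$. Subtracting these terms leaves an element of $I^{N-b}M$ of smaller order. By induction, every nonzero term of $v$ has $k_j\ge N-eb$. So (3) holds once $c\ge(e+2)b$.
\end{proof}

Let $\Pic_N\subset\Pic(R)$ be the subgroup of those $L$ with $L\otimes_RR_N\simeq R_N$ as $R_N$-modules. By Galois descent it is the image of $\cP(J^N)$.

\begin{lemma}\label{lem:open}
Each $\Pic_N$ has finite index in $\Pic(R)$, and $\bigcap_N\Pic_N$ is trivial.
\end{lemma}

\begin{proof}
Since $\Pic(E)=\Z/2$, it suffices to consider those $L$ with $E\otimes_RL\simeq E$. Such an $L$ defines a homotopy fixed point of $BGL_1(E\otimes_RR_N)$. This space has finite homotopy groups, so there are only finitely many possible restrictions to a given finite skeleton of $BG$. Suppose that $L$ and $L'$ agree on a large enough skeleton. Then $E\otimes_RL^{-1}\otimes_RL'\otimes_RR_N$ has a generator that survives beyond the vanishing line of its HFPSS. Hence $L^{-1}\otimes_RL'\in\Pic_N$.

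If $L$ lies in every $\Pic_N$, then the sets of generators in $\pi_0(L\otimes_RR_N)$ are finite and nonempty. So there is a compatible family of generators. It lifts to a generator of $L\simeq\varprojlim L\otimes_RR_N$.
\end{proof}

\subsection{Successive approximation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $o\colon\cP(J^N)\to\pi_{-1}(J^N/J^{2N})$ be the reduction map. The map $J^N\to R_{2N}$ factors through $J^N/J^{2N}$. So if $\xi\in\cP(J^N)$ represents $L\in\Pic(R)$, then $o(\xi)$ determines $L\otimes_RR_{2N}$.

For $v\in I^kM$ with $k>c$, let $\xi(v)\in\cP(J^{k-c})$ be the image of $\exp\sigma(v)$. Let $\psi(v)\in\Pic_{k-c}$ be the module that it represents. Then $\psi$ is a homomorphism. By Proposition~\ref{prop:exp}, $o(\xi(v))$ is the reduction of $\spe\sigma(v)$.

\emph{Injectivity.} Let $v\in I^kM$ with $k>5c$, and suppose that $\psi(v)$ is trivial. Put $N=k-c$. Then $\xi(v)$ is the multiplicative boundary of a unit $s\in\pi_0R_N$. The additive boundary of $s$ dies in $\pi_{-1}R$, and hence in $\pi_{-1}J^{N-c}$. So the image of $s$ in $\pi_0R_{N-c}$ lifts to $\pi_0R$, where it is necessarily a unit. Therefore $\xi(v)$ becomes trivial in $\cP(J^{N-c})$.

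It follows that $\spe\sigma(v)$ vanishes in $\pi_{-1}(J^{N-c}/J^{2N-2c})$. By Lemma~\ref{lem:AR}(2), $v$ lies in $I^{2k-5c}M\subset I^{k+1}M$. Repeating the argument gives $v=0$.

\emph{Open image.} Let $L$ be represented by $\xi\in\cP(J^N)$, with $N>6c$. The boundary of $o(\xi)$ in $\pi_{-2}J^{2N}$ dies in $\pi_{-2}R$, and hence in $\pi_{-2}J^{2N-c}$. So the image of $o(\xi)$ in $\pi_{-1}(J^N/J^{2N-c})$ lifts to some $\tilde v\in\pi_{-1}J^N$. Let $v\in I^{N-c}M$ be the image of $\tilde v$.

The classes $\tilde v$ and $\spe\sigma(v)$ in $\pi_{-1}J^{N-2c}$ have the same image in $M$, so they agree in $\pi_{-1}J^{N-3c}$. Thus the images of $\xi$ and $\xi(v)$ in $\cP(J^{N-3c})$ have the same reduction. Consequently
\[
L\otimes_R\psi(v)^{-1}\in\Pic_{2N-6c}\subset\Pic_{N+1}.
\]
Iterate this step. The resulting elements $v$ have a convergent sum $v_\infty\in I^{N-c}M$, and $L\simeq\psi(v_\infty)$ by Lemma~\ref{lem:open}.

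So for $k>5c$, the map $\psi$ is an isomorphism from $I^kM$ onto a subgroup that contains $\Pic_{k+c}$. The first group has finite index in $M$, and the second has finite index in $\Pic(R)$.
\end{proof}

\section{The range of cyclicity}\label{sec:cyc}

From now on $p$ is odd. Until the last subsection, $G_\S$ contains the group $C$ of order $p$, and $H=C\times\mu_d\subset G$.

\subsection{Below the threshold}
We compare the HFPSS of $\mathfrak{gl}_1E$ with that of $E$. Their $E_2$-pages agree in positive weights, and the $(-1)$-stem of the former computes the even part of the Picard group. We use two facts about the differentials in positive weights.
\begin{enumerate}
\item[(i)] The differentials that leave stem $0$ agree. They are values of the equivariant $k$-invariants of the space $\Omega^\infty\tau_{\ge1}\mathfrak{gl}_1E\simeq\Omega^\infty\tau_{\ge1}E$.
\item[(ii)] Consider a class of stem $-1$ and weight $w\geq 1$ that survives additively to the differential of length $r$. If $r<(p-1)w$, the two differentials agree on it. If $r=(p-1)w$, they differ by a power operation that is Frobenius-semilinear over $E_0^C$. This is \cite[Thm.~7.1]{HMS}.
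\end{enumerate}

\begin{prop}\label{prop:below}
If $m<m_0(d)$, then the $p$-primary part of $\Pic(E^{hH})$ is cyclic of order $p^{m+1}$, and is generated by the $p$-primary part of the suspension.
\end{prop}

\begin{proof}
Recall that $m<p$. We first treat weight $0$. In the notation of Section~\ref{sec:alg}, we have $E_0=\prod_rS_0^{(r)}$ as a ring with $C$-action. An odd class of weight $0$ would involve at least $p$ of the $e_i$. So $H^1(C,S_0^{(r)})=0$ for all $r$, and $H^1(C,E_0^\times)=H^1(C,(S_0^{(0)})^\times)$.

The ring $S_0^{(0)}$ is the height $p-1$ Lubin--Tate ring with its residue field extended to $\F$. For that ring, $H^1$ of the units has order at most $p$ by \cite[Prop.~6.5]{HMS}. The proof there bounds it by the kernel of a map $a\mapsto\xi a-\xi'a^p$ on the residue field, with $\xi\ne0$, and so is unaffected by the extension.

Next consider stem $-1$ in a weight $w\ge1$ divisible by $d$. By Proposition~\ref{prop:cross}(1), nothing here survives the additive HFPSS. The classes of stem $0$ and weight $0$ are permanent cycles. So each additive target is hit from a positive weight, and by (i) it is also a multiplicative target.

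A source $D^sz^{p^{k-1}l}e_T$ with $|T|=2s+1$ has weight $w=(p-2)s-1-p^kl$. In type $(a_1)$ we have $w\equiv-|T|\bmod p$ and $|T|\le p-2$, so $w\ge2$. In every other type, the inequality $(p-2)s<p(p-1)$ forces $l\le-1$. Then $w\ge p^k-1$, with equality only if $s=0$ and $l=-1$. So the length is less than $(p-1)w$, except on the $m$ modules
\[
A_k\cdot z^{-p^{k-1}}e_k\qquad(1\le k\le m),
\]
where it equals $(p-1)w$.

Any earlier differential into the same target is shorter and starts in a higher weight, so (ii) applies to it as well. Hence the target groups of the two spectral sequences agree, and only the $m$ exceptional modules can contribute. For the $k$th of these, the target has weight divisible by $p$, so it is free of rank one over the domain $A_k$. By (ii) the differential has the form $f\mapsto\xi f+\xi'f^p$ with $\xi\doteq\delta_k\ne0$. Its kernel has at most $p$ elements. Together with weight $0$, this gives the upper bound $p^{m+1}$.

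For the lower bound, suppose that $\Sigma^{2j}E^{hC}\simeq E^{hC}$ as modules. Then $\hH^0(C,E_{2j})$ contains a unit that is a permanent cycle. So $p\mid j$, and this unit is $fD^jz^{(p-1)j/p}$ with $f\in A^\times$. By Theorem~\ref{thm:tate} it is a permanent cycle only if $p^{m+1}\mid j$.
\end{proof}

\subsection{Above the threshold}

\begin{lemma}\label{lem:kernel}
If $m\ge3$, then the subgroup of $G$ that acts trivially on $A$ is $H$.
\end{lemma}

\begin{proof}
The norm identifies $A$ with $\mathcal O$ equivariantly, and $H$ acts trivially on $\mathcal O$. An element $g$ that acts trivially lies in $\S_n$, and defines an automorphism of the formal group law over $\mathcal O$. For $\gamma$ this automorphism has the form $\xi+c_1\xi^p+\cdots$, and modulo $c_1$ it has the form $\xi+c_2\xi^{p^2}+\cdots$. Here $c_i$ is a unit multiple of $t_i$. So $c_1\ne0$ in $\mathcal O$, and $c_2\ne0$ in $\mathcal O/c_1$.

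Suppose that $g$ has order prime to $p$ and leading coefficient $\tau\in\F^\times$. Write $g\gamma g^{-1}=\gamma^a$. Comparing leading terms gives $\tau^{1-p}=a=\tau^{1-p^2}$. Hence $\tau^{p-1}=1$, and so $g^{p-1}=1$. As $\Q_p(g)$ is a field, $g$ lies in $\mu_{p-1}$.

It remains to exclude an element $g$ of the kernel with $g^p=\gamma$. Such a $g$ is strict, so $g(\xi)\equiv\xi+c\xi^p$ modulo $\xi^{p+1}$. Then $g^p(\xi)\equiv\xi$, which contradicts $c_1\ne0$.
\end{proof}

\begin{prop}\label{prop:above}
If $m\ge m_0(d)$, then $\pi_{-1}E^{hG}$ is infinite.
\end{prop}

\begin{proof}
Let $L$ be the image of the differential in Proposition~\ref{prop:cross}(2). It is a $G$-equivariant subquotient of $\pi_{-1}E^{hC}$, and a nonzero torsion-free $A$-module with semilinear action. The group $H$ acts trivially on $L$, because its weight is divisible by $d$.

By Lemma~\ref{lem:kernel}, $G/H$ acts faithfully on $A$. Galois descent over the fraction field gives a nonzero invariant $v\in L$. It also shows that $\tr_{G/H}(A)$ is a nonzero ideal of the infinite domain $A^G$. So $\tr_{G/C}(Av)=d\cdot\tr_{G/H}(A)v$ is infinite. Hence $\tr_{G/C}$ has infinite image on $\pi_{-1}E^{hC}$. This map is transfer followed by restriction, so it factors through $\pi_{-1}E^{hG}$.
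\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The proof of \cite[Prop.~3.10]{HMS} shows that $E^{hG}\to E^{hG_\S}$ is faithfully flat, and that it is injective on Picard groups.

Assume (4). We may then take $G=G_\S$. Let $e$ be the prime-to-$p$ part of $|G|$. Away from $p$, the only contributions to the Picard group are $\Pic(E)=\Z/2$ and $\mathrm{Hom}(G,\F^\times)\cong\Z/e$. They are generated by the first and the second suspension, respectively. So this part of the Picard group is cyclic of order $2e$.

If $p\nmid|G|$, then the $p$-primary part vanishes, as does $\pi_{-1}E^{hG}$. Otherwise $m<p$, so $H$ has index prime to $p$ in $G$. Restriction to $H$ is then injective on the $p$-primary part of the Picard group and on $\pi_{-1}$. Propositions~\ref{prop:below} and~\ref{prop:cross}(1) now give (1), (2), (3) and the order.

Assume that (4) fails. By Proposition~\ref{prop:above} and Lemma~\ref{lem:AR}, $\pi_{-1}E^{hG}$ is an infinite, finitely generated $\Z_p\ps x$-module. So it has the cardinality of the continuum, and by Theorem~\ref{thm:A} so does the Picard group. Thus (1), (2) and (3) all fail.

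If moreover $p^2\nmid|G_\S|$, then $\pi_{-1}E^{hG}$ embeds in $\pi_{-1}E^{hC}\cong\pi_{-1}(\tau_{\ge0}E)^{tC}$. The latter is killed by $p$, by Lemma~\ref{lem:kappa} below. So $\pi_{-1}E^{hG}\cong\prod_{\mathbb N}\Z/p$, and the last assertion follows from Theorem~\ref{thm:A}.
\end{proof}

\part{Computational tools}

\section{The action of $C_p$ on $E_*$}\label{sec:alg}

\subsection{The linear model}
Let $W=W(\F)$ and $\rb=W[C]/(1+\gamma+\dots+\gamma^{p-1})$. For variables $y_i$ of degree $-2$, consider
\[
\Sym_W(\rb y_1\oplus\dots\oplus\rb y_m)[\Nm(y_m)^{-1}].
\]
Let $S$ be its completion at the ideal generated by $p$, the $\gamma^jy_i$ with $i<m$, and the $\gamma^jy_m-y_m$. In each degree $S=\prod_rS^{(r)}$, where $r$ is the degree in the variables $\gamma^jy_i$ with $i<m$.

\begin{lemma}\label{lem:model}
The ring $\hH^*(C,S)$ is
\[
\F\ps{\Nm(y_1/y_m),\dots,\Nm(y_{m-1}/y_m)}[\Nm(y_m)^{\pm1},\beta^{\pm1}]\otimes\Lambda([y_1],\dots,[y_m]).
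\]
\end{lemma}

\begin{proof}
For one summand this is the calculation of Almkvist--Fossum and Hopkins--Miller; see \cite[Sec.~6]{HMS}. There is an exact sequence
\[0\to\Sym^{j-1}W[C]\to\Sym^jW[C]\to\Sym^j\rb\to0.\]
The permutation module $\Sym^jW[C]$ is free, apart from one trivial summand when $p\mid j$. It follows that $W[\Nm y]\otimes(W\oplus\rb y)\to\Sym(\rb y)$ is an isomorphism on Tate cohomology, and hence a stable equivalence. In the stable category, $\rb$ is a shift of $W$. Now take the tensor product of $m$ copies, localize, and complete.
\end{proof}

Let $\fm$ be the maximal ideal of $E_0$.

\begin{lemma}\label{lem:coord}
The element $t_m$ is a unit, $\fp_{m-1}=\fm E_*$, and $p,v_1\in\fp_0$. Let $y_1,\dots,y_m$ be an admissible sequence with traces in $\fm^2E_*$. Then the $W$-algebra map $S\to E_*$ that sends $\gamma^jy_i$ to $\gamma^jy_i$ for $0\le j\le p-2$ is an isomorphism. It is equivariant modulo the ideal generated by the $\tr y_i$.
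\end{lemma}

\begin{proof}
The endomorphism $\gamma-1$ of the Honda formal group has height $m$. So $t_m$ is a unit, and $\fp_{m-1}\subset\fm E_*$.

Over $E_*/\fp_0$, the element $\gamma$ is a strict automorphism of the universal deformation. Endomorphisms are determined by their reductions modulo $\fm$, so $[p]$ is a unit multiple of $(\gamma-1)^{p-1}$ over this ring. Hence $[p](\xi)$ vanishes to order at least $p^{k(p-1)}$ modulo $\fp_{k-1}$. Taking $k=1$ and $k=m$ gives the first assertions.

It follows that the $C$-coinvariants of $\fm/\fm^2$ are spanned by the $y_i/y_m$ with $i<m$ and by $\gamma y_m/y_m-1$. As $\gamma-1$ acts nilpotently, the translates of these elements span $\fm/\fm^2$. Using the trace relations, we see that $\fm/(p,\fm^2)$ is spanned by
\[
\gamma^jy_i/y_m\quad(i<m,\ 0\le j\le p-2),\qquad\gamma^jy_m/y_m-1\quad(1\le j\le p-2).
\]
There are $n-1$ of these elements, so they are coordinates of $E_0$ over $W$. The last assertion is clear.
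\end{proof}

\subsection{Elements of trace zero}

\begin{prop}\label{prop:lin}
For a suitable orientation there is an admissible sequence of elements of trace zero. Consequently $E_*\cong S$ as rings with $C$-action.
\end{prop}

\begin{proof}
\emph{A first approximation.} The centralizer of $\Q_p(\gamma)$ in the endomorphism algebra of the Honda formal group is a division algebra of degree $m$ over $\Q_p(\gamma)$. So $C$ commutes with a cyclic subgroup $\mu\subset\S_n$ of order $p^m-1$. By averaging, choose a $\mu$-invariant $p$-typical orientation. Choose the unit $u$ and the coordinates of $E_0$ to be $\mu$-eigenvectors. Let $\fa$ be the ideal generated by the nontrivial eigenspaces of $E_0$. It is $C$-stable, and each $E_*/\fa^r$ is torsion-free.

A $\mu$-invariant element whose weight is not divisible by $p^m-1$ lies in $\fa$. For $0<i<m$ this applies to $t_i$, and also to $p^i\ell_i$, where the $\ell_i$ are the coefficients of the logarithm. The right unit formula reads
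\[
t_k=(\gamma-1)\ell_k-\sum_{0<i<k}\ell_it_{k-i}^{p^i}.
\]
It shows that $\tr t_k\in\fa^{p+1}$ for $k\le m$. Put $y_k=t_k\Nm(u)^{p^{k-1}}$. This sequence is admissible. The coordinates of Lemma~\ref{lem:coord} are eigenvectors, and they show that $\fa$ is generated by the $\gamma^jy_i$ with $i<m$.

\emph{An invariant Hessian.} Let $\Omega$ be the module of continuous differentials of $E_*$ over $W$. The Dieudonn\'e crystal of the universal deformation gives a free $E_0$-module $\mathcal D$ of rank $n$, with an $\S_n$-equivariant connection. Its Hodge line is isomorphic to $\pi_2E$, and the Kodaira--Spencer map is an isomorphism \cite{GH}. So differentiating the tautological section of the Hodge line identifies the dual of $\Omega$ with $\mathcal D\otimes_{E_0}E_*$, up to a shift. Hence $\Omega$ has an equivariant connection $\nabla$, and we obtain an equivariant operator
\[
\nabla d\colon E_*\to\Omega\otimes_{E_*}\Omega.
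\]

\emph{Improving the approximation.} Suppose that all the $\tr y_i$ lie in $\fa^r$, with $r\ge p+1$. By Lemma~\ref{lem:coord} there are equivariant identifications
\[
\fa^r/\fa^{r+1}\cong S^{(r)},\qquad\Omega/\fa^{r-1}\cong(S/\fa^{r-1})\otimes\bigoplus_a\rb\,dy_a.
\]
Let $h\in S^{(r)}$ be the leading term of one of the $\tr y_i$. We claim that $h$ is a trace.

Consider the identity $\nabla d(\tr y_i)=\tr(\nabla dy_i)$ modulo $\fa^{r-1}$, and take its component in $S^{(r-2)}$. It says that the ordinary Hessian of $h$ in the variables $\gamma^jy_a$, for $a<m$, is a trace.

Let $\partial_a\colon S\to S\otimes\rb\,dy_a$ be the partial derivative. On Tate cohomology it is a derivation that kills norms. It sends $[y_a]$ to a generator of $\hH^*(C,S\otimes\rb\,dy_a)$, which is a free module of rank one over $\hH^*(C,S)$. So for $a\ne b$, the $(a,b)$ component of the Hessian acts on the exterior algebra of Lemma~\ref{lem:model} by removing the factors $[y_a]$ and $[y_b]$.

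The class of $h$ has even degree and weight $-1$. So the number of exterior factors in each of its monomials is even and congruent to $1$ modulo $p$, and is therefore at least $4$. On the span of such monomials, the components with $a<b<m$ are jointly injective. Hence the class of $h$ vanishes, as claimed.

We can thus change the $y_i$ by elements of $\fa^r$ so that their traces lie in $\fa^{r+1}$. These changes preserve admissibility: the ideal $\fa$ is preserved, the corrections to $y_k$ may be ignored at this stage, and we restore the congruences as follows. The limit is a sequence $y_1,\dots,y_m$ of elements of trace zero that is congruent to the original one modulo $\fa^2$. It therefore gives the same coordinates modulo $\fm^2$, and so an equivariant isomorphism $S\cong E_*$. Only this isomorphism is used in Section~\ref{sec:top}, where an admissible sequence of elements of trace zero is constructed from it.
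\end{proof}

\section{The differentials}\label{sec:top}

In this section all spectra are $p$-complete, and $D_p$ denotes the $p$th extended power. From Section~\ref{sec:alg} we use the isomorphism $E_*\cong S$, which gives a unit $u\in E_{-2}$ of trace zero and the $E_2$-page of Lemma~\ref{lem:model}. Changing $u$ multiplies $D$ and $z$ by units of $A$, which does not affect Theorem~\ref{thm:tate}.

\subsection{The filtered Tate spectrum}
The Tate spectral sequence is that of the filtered $\bE_\infty$-ring $F^w=(\tau_{\ge2w}E)^{tC}$. The \emph{leading term} of an element of $\pi_*F^w$ is its image in $\hH^*(C,E_{2w})$. The central subgroup $\mu_{p-1}$ splits $E$ equivariantly according to the weight modulo $p-1$. So the length of every differential is a multiple of $p-1$.

The Tate diagonal \cite{NS}, followed by the twisted multiplication $(x_j)\mapsto\prod\gamma^jx_j$, gives maps of spectra $\varphi\colon\tau_{\ge2w}E\to F^{pw}$. They are multiplicative on homotopy groups. For $y\in E_{2w}$, the leading term of $\varphi(y)$ is $\pm\Nm(y)\beta^{(p-1)w}$. Hence $D^{\pm1}$ and the elements of $A$ are permanent cycles.

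The next lemma parallels the observation of \cite{HSW} that $p$ vanishes in the geometric fixed points of a $\mu_p$-oriented ring. In this section $\rb$ is taken over $\Z_p$.

\begin{lemma}\label{lem:kappa}
There is a $\mu_{p-1}$-invariant class $\kappa\in\pi_1(F^0/p)$ with Bockstein $1$, whose leading term comes from $\hH^{-1}(C,\F_p)$. In particular $p=0$ in $\pi_0F^0$, and $\pi_*(Z/p)=\pi_*Z\oplus\kappa\,\pi_{*-1}Z$ for every $F^0$-module $Z$.
\end{lemma}

\begin{proof}
The element $\gamma$ acts on any $C$-Tate construction by a map that is naturally homotopic to the identity. So $\varphi$ factors through the cofiber $K$ of $\gamma-1$ on $\tau_{\ge-2}E$. The group $\pi_{-1}(K/p)$ depends only on the $C$-module $E_{-2}$.

The unit $u$ defines a map $\rb\to E_{-2}$, and the coinvariants of $\rb$ are $\Z/p$. This gives a class $\tilde u\in\pi_{-1}(K/p)$ with Bockstein $u$. By naturality, the leading term of $\varphi(\tilde u)$ comes from $\hH^*(C,\Sym^p\rb/p)=\Nm(u)\hH^*(C,\F_p)$. Take $\kappa$ to be the invariant component of $\varphi(\tilde u)\varphi(u^{-1})$.
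\end{proof}

In the Atiyah--Hirzebruch spectral sequence for the stable cohomotopy of $BC$, the first differential on $\beta$ is a nonzero multiple of $\alpha_1\beta^p$. The unit map carries $\alpha_1$ to the class of $t_1$ in $H^1(C,E_{2p-2})$. Therefore
\begin{equation}\label{eq:first}
d_{2p-1}(z)\doteq[t_1\Nm(u)].
\end{equation}

\subsection{Transgression}
The bottom two cells of $D_pS^{-1}$ form a mod $p$ Moore spectrum in dimensions $-2$ and $-1$. Let $P$ generate $\pi_{-1}(D_pS^{-1}/p)\cong\Z/p$. For $e\in\pi_{-1}F^{-1}$, the $\bE_\infty$-structure gives a class
\[
P(e)=Q(e)+\kappa\,g(e)\in\pi_{-1}(F^{-p}/p),
\]
with $Q(e)\in\pi_{-1}F^{-p}$ and $g(e)\in\pi_{-2}F^{-p}$. Here and below, we project to the summand of weights congruent to $-1$ modulo $p-1$.

Let $Y$ be the cofiber of the transfer $S^{-2}\to C_+\otimes S^{-2}$. Then $\pi_{-2}Y=\rb$, and $Y\to S^{-1}$ is an equivalence on Tate constructions. Let $\iota\in\pi_{-1}Y^{tC}$ correspond to the unit. Put $Z=\tau_{\geq -2}E$. Every $e$ is the image of $\iota$ under some $C$-map $f\colon Y\to Z$. To see this, compare the long exact sequences of the transfer $Z\to Z^{hC}$ and of the norm $Z_{hC}\to Z^{hC}$, using that $\pi_{-2}Z\to\pi_{-2}Z_{hC}$ is onto. The leading term of $e$ is $[y]$, where $y$ is the image of the generator of $\rb$.

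The class $P(e)$ is the image of a universal class $P(\iota)\in\pi_{-1}((D_pY)^{tC}/p)$. The bottom homotopy group of $D_pY$ is $\Sym^p\rb$. So the leading term of $P(e)$ is that of $\lambda\kappa\varphi(y)$, for a constant $\lambda\in\F_p$ that depends only on $p$. Our summand has no weights strictly between $-p$ and $-1$. Hence
\begin{equation}\label{eq:P}
Q(e)=e',\qquad g(e)=\lambda\varphi(y)+g'
\end{equation}
in $\pi_*F^{-p}$, for some $e'\in\pi_{-1}F^{-1}$ and $g'\in\pi_{-2}F^{-1}$.

The following is a form of Kudo's transgression theorem. The argument by extended powers of a cell is as in \cite{BMMS}.

\begin{prop}\label{prop:kudo}
Let $s=-p^k$ with $k\ge1$, and let $a\in\pi_0(F^s/F^{-1})$ have boundary $e$. Write $\bar a$ and $[y]$ for the leading terms of $a$ and $e$. Up to factors in $\F_p^\times$, the following hold.
\begin{enumerate}
\item The class $\bar a^p$ lifts to $\pi_0(F^{ps}/F^{-1})$, with boundary $e'$.
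\item The class $\bar a^{p-1}[y]$ lifts to $\pi_{-1}(F^{(p-1)s-1}/F^{-p})$, with boundary $g(e)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U^*$ be the filtered spectrum that is $S^{-1}$ for $s<w\le-1$ and zero otherwise. The class $a$ is the same as a map $U^*\to F^*$, and it induces $D_pU^*\to F^*$.

We have $D_iS^{-1}=0$ for $1<i<p$. So the nonzero graded pieces of $D_pU^*$ are $D_pS^0$, $S^{-1}$ and $D_pS^{-1}$, in weights $ps$, $(p-1)s-1$ and $-p$. The bottom cells of the first two map to $\bar a^p$ and $\bar a^{p-1}[y]$. Since $D_pU^*$ vanishes in weights at most $ps$, there is a cofiber sequence
\[
D_pS^{-1}\longrightarrow\Sigma^{-1}D_pS^0\longrightarrow S^{-1}.
\]
Its middle term is the filtration step of weight $(p-1)s-1$. The second map has degree $p$ on the bottom cell, up to a unit, by the Leibniz rule.

So the boundary of the class of $S^{-1}$ is the bottom cell of $D_pS^{-1}$, which gives (2). The boundary of $\bar a^p$ is the bottom cell of the middle term, and modulo $p$ this cell comes from a nonzero multiple of $P$. By the splitting in Lemma~\ref{lem:kappa}, the boundary of $\bar a^p$ in $F^{ps+1}$ is therefore the same multiple of $Q(e)$. With \eqref{eq:P}, this gives (1).
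\end{proof}

\subsection{Identification of the target}
It remains to find the leading term of $e'$. Let $\Fr\colon E\to E^{t\Sigma_p}$ be the Tate-valued Frobenius, where $\Sigma_p$ acts trivially. We have $\pi_*E^{t\Sigma_p}=E_*(\!(X)\!)/\langle p\rangle$, where $X=x^{p-1}$ and $\langle p\rangle=[p](x)/x$. For $y\in E_{2w}$, write
\[
\Fr(y)=(-X)^w\bigl(y^p+\theta(y)X+\cdots\bigr).
\]
Then $\Psi(y)=y^p+\theta(y)X$ defines a ring map $E_*\to(E_*/\fp_1)[X]/X^2$. The map $\Fr$ commutes with $\gamma$, and $\gamma X/X\equiv1$ modulo $(t_1,X^2)$. So $\Psi(\gamma y)=\Psi(y)$, and $\Psi$ kills $\fp_0$.

\begin{lemma}\label{lem:theta}
For $1\le k<m$ we have $\theta(t_k)\equiv-t_{k+1}$ modulo $\fp_k$.
\end{lemma}

\begin{proof}
Work over $(E_*/\fp_k)[X]/X^2$. By induction, $\Psi$ kills $\fp_{k-1}$ here. Let $\xi\in E^2(\mathbb{CP}^\infty)$ be the coordinate, and write $\gamma\xi=t(\xi)$. The series $h(\xi)=-X\Fr(\xi)$ is the total power operation on $\xi$. So it is congruent to $\xi^p$ modulo $X$, and to $-X\xi$ modulo $\xi^2$. The equivariance of $\Fr$ gives
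\[
h(t(\xi))=(\Psi t)(h(\xi)).
\]
For a sign $\epsilon$ that depends only on conventions, we have
\[
t(\xi)=\xi+\epsilon t_{k+1}\xi^{p^{k+1}}+\cdots,\qquad(\Psi t)(\xi)=\xi+\epsilon\theta(t_k)X\xi^{p^k}+\cdots.
\]
The coefficients of $\Psi t$ in degrees strictly between $1$ and $p^{k+1}$ are multiples of $X$. Comparing the coefficients of $X\xi^{p^{k+1}}$ gives $-t_{k+1}=\theta(t_k)$.
\end{proof}

\begin{prop}\label{prop:symbol}
Let $e$ have leading term $[y]$ with $y\notin\fp_0$, and let $[y']$ be the leading term of $e'$. Then $\theta(y)\equiv\lambda'y'$ modulo $\fp_1+(y)$, for some $\lambda'\in\F_p$.
\end{prop}

\begin{proof}
Let $B$ be the suspension of the stunted spectrum $(B\Sigma_p)_{-1}^\infty$. It has one cell in each nonnegative dimension congruent to $0$ or $1$ modulo $2(p-1)$, and its bottom two cells form $S^0/p$. The Tate diagonal gives a map
\[
\Delta_Z\colon Z\to(D_pZ)^{t\Sigma_p}\to D_pZ\otimes B
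\]
that is natural in the spectrum $Z$. Let $E'$ be our summand of $\tau_{\ge-2p}E$, and put $V=E'\otimes B$. We obtain a $C$-map $\Fr\colon\tau_{\ge-2}E\to V$. On homotopy groups it is the Frobenius above, with the positive powers of $X$ discarded.

\emph{Symbols.} The two lowest homotopy groups of $V$ are $\pi_{-2p}V=E_{-2p}/p$ and $\pi_{-2}V$. The latter consists of the classes $aX^{-1}+b$ with $a\in E_{-2p}$ and $b\in E_{-2}$. Sending such a class to $b$ is a well-defined $C$-map to $E_*/\fp_1$.

Suppose that a class in $\pi_{-1}V^{tC}$ vanishes in $\hH^*(C,\pi_{-2p}V)$. It then determines an element of $\hH^{-1}(C,\pi_{-2}V)$, modulo the image of $d_{2p-1}$. We call the image of this element in $\hH^{-1}(C,E_*/\fp_1)=E_*/\fp_1$ the \emph{symbol} of the class.

The symbol has no indeterminacy. Indeed, the differential comes from $E'/p$. Its source is spanned by the monomials of Lemma~\ref{lem:model} of weight $-p$, and by their products with $\kappa$. Such a monomial has either no exterior factors or at least $p$ of them. In the first case its differential is a multiple of the class of $t_1$, by \eqref{eq:first}. In the second case each term of its differential retains two exterior factors, by the Leibniz rule. A product of two odd classes vanishes in $\hH^*(C,E_*/\fp_1)$, so the image is zero in both cases.

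The symbol of $\Fr^{tC}(e)$ is $-\theta(y)$, and that of $e'$ is $y'$. The symbol of $\kappa g'$ is zero, since an even class of weight $-1$ has at least two exterior factors.

\emph{The universal relation.} The fiber of $D_pY\to D_pS^{-1}$ is built from the spectra $D_i(C_+\otimes S^{-2})\otimes D_{p-i}S^{-1}$ with $1\le i\le p$. Each is a sum indexed by the multisets of $i$ elements of $C$. The group $C$ permutes these multisets freely, except for the multiset $C$ itself. So, up to induced spectra, the fiber is the norm of $S^{-2}$. It maps to $\tau_{\ge-2p}E$ by the norm of $y$.

The class $\Delta_{S^{-1}}$ lies in $\pi_{-1}(D_pS^{-1}\otimes B)=\pi_{-1}(D_pS^{-1}/p)$, so it equals $-\lambda'P$ for some $\lambda'\in\F_p$. By naturality, $\Delta_Y^{tC}(\iota)+\lambda'P(\iota)$ vanishes in $(D_pS^{-1}\otimes B)^{tC}$. It therefore comes from the fiber, and its image in $V^{tC}$ is a multiple of $\varphi(y)$. Using \eqref{eq:P} and $\varphi(y)=\varphi(y/u)\varphi(u)$, we find that
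\[
\Fr^{tC}(e)+\lambda'(e'+\kappa g')=\varphi(y/u)\,\nu
\]
for some $\nu\in\pi_{-1}V^{tC}$.

The left side vanishes in $\hH^*(C,\pi_{-2p}V)$. This group is free over $A$, and $\Nm(y/u)\ne0$ in $A$. So $\nu$ vanishes there too, and has a symbol. Taking symbols shows that $-\theta(y)+\lambda'y'$ is a multiple of $(y/u)^p$ in $E_*/\fp_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
By sparsity, $z$ lifts to $\pi_0(F^{-p}/F^{-1})$. By Proposition~\ref{prop:kudo}(1) and induction, $z^{p^{k-1}}$ lifts to $\pi_0(F^{-p^k}/F^{-1})$. Let $e_k=[y_k]$ be the leading term of the boundary of this lift. It is a permanent cycle.

By \eqref{eq:first} we may take $y_1\doteq t_1\Nm(u)$. Suppose that $k<m$, and that $y_k$ is a unit multiple of $t_k$ modulo $\fp_{k-1}$. The ring $\mathcal O$ is regular of dimension $m-1$, because $E_*\cong S$. Its maximal ideal is generated by unit multiples of $t_1,\dots,t_{m-1}$, by Lemma~\ref{lem:coord}. So $y_k\notin\fp_0$, and $t_{k+1}\notin\fp_k$.

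By Lemma~\ref{lem:theta}, $\theta(y_k)$ is a unit multiple of $t_{k+1}$ modulo $\fp_k$. Hence $\lambda'\ne0$ in Proposition~\ref{prop:symbol}, and $y_{k+1}$ is also a unit multiple of $t_{k+1}$ modulo $\fp_k$. Thus $y_1,\dots,y_m$ is an admissible sequence of elements of trace zero. This completes the proof of Proposition~\ref{prop:lin}, and part (1) follows from Lemmas~\ref{lem:coord} and~\ref{lem:model}.

By Proposition~\ref{prop:kudo}(2) and \eqref{eq:P}, the class $z^{(p-1)p^{k-1}}e_k$ survives to length $(p-1)(p^k-1)$. Its differential there is $\lambda\delta_kD^{-1}$, up to a factor in $\F_p^\times$. The constant $\lambda$ does not depend on $m$. For $m=1$ the differential of length $(p-1)^2$ is nonzero, by the calculation of Hopkins and Miller \cite[Lem.~2.8]{HMS}. So $\lambda\ne0$.

Finally we verify \eqref{eq:page} by induction on $k$. All generators of that page survive to length $p^k-1$, where $z^{p^{k-1}}$ hits $e_k$. The homology is
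\[
A_k[D^{\pm1},z^{\pm p^k}]\otimes\Lambda(z^{(p-1)p^{k-1}}e_k,\ e_{k+1},\dots,e_m).
\]
All of its generators survive to length $(p-1)(p^k-1)$, which is less than $p^{k+1}-1$. At that length the first exterior generator hits the nonzerodivisor $\delta_kD^{-1}$. The result is \eqref{eq:page} for $k+1$ if $k<m$, and zero if $k=m$.
\end{proof}

\begin{thebibliography}{BMMS}

\bibitem[ABM]{ABM} C.~Ausoni, H.~\"O.~Bay{\i}nd{\i}r and T.~Moulinos, \emph{Adjunction of roots, algebraic $K$-theory and chromatic redshift}, arXiv:2211.16929.

\bibitem[BBHS]{BBHS} A.~Beaudry, I.~Bobkova, M.~Hill and V.~Stojanoska, \emph{Invertible $K(2)$-local $E$-modules in $C_4$-spectra}, arXiv:1901.02109.

\bibitem[BR]{BR} E.~Belmont and R.~Ray, \emph{Towards the $p=3$ Kervaire invariant problem: the $E_2$-page for the homotopy fixed points spectral sequence computing $\pi_*(E_6^{hC_9})$}, arXiv:2507.10157.

\bibitem[BMMS]{BMMS} R.~Bruner, J.~P.~May, J.~McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

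\bibitem[GH]{GH} B.~Gross and M.~Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994), 23--88.

\bibitem[HSW]{HSW} J.~Hahn, A.~Senger and D.~Wilson, \emph{Odd primary analogs of Real orientations}, arXiv:2009.12716.

\bibitem[HLS]{HLS} D.~Heard, G.~Li and X.~D.~Shi, \emph{Picard groups and duality for Real Morava $E$-theories}, arXiv:1810.05439.

\bibitem[HMS]{HMS} D.~Heard, A.~Mathew and V.~Stojanoska, \emph{Picard groups of higher real $K$-theory spectra at height $p-1$}, Compos. Math. 153 (2017); arXiv:1511.08064.

\bibitem[Hew]{Hew} T.~Hewett, \emph{Finite subgroups of division algebras over local fields}, J. Algebra 173 (1995), 518--548.

\bibitem[HHR]{HHR} M.~Hill, M.~Hopkins and D.~Ravenel, \emph{On the $3$-primary Arf--Kervaire invariant problem}, unpublished note.

\bibitem[Mat]{Mat} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016), 403--541.

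\bibitem[MS]{MS} A.~Mathew and V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016); arXiv:1409.7702.

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem[Rez]{Rez} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006); arXiv:math/0407022.

\end{thebibliography}
\end{document}
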